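\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Aut}{Aut}

\title[Seshadri constants and fibrations]{Seshadri constants at very general points and fibrations in characteristic $p>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend to positive characteristic, in every dimension, the Ein--K\"uchle--Lazarsfeld bound for Seshadri constants at very general points and the Nakamaye--Hwang--Keum fibration theorem. Up to dimensional constants, both keep their form when $-K_X$ is pseudoeffective. In general they need a polynomial correction involving $K_X$, whose optimal degree we determine.
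\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the local positivity of a divisor at a very general point of a variety in positive characteristic. We begin with the invariant that measures it.

\begin{defn}
Let $L$ be a nef and big $\bQ$-Cartier $\bQ$-divisor on a projective variety $X$ over an uncountable algebraically closed field. Its \emph{Seshadri constant} at a smooth point $x$ is
\[
\epsilon(L,x)=\inf_{C\ni x}\frac{(L\cdot C)}{\mult_xC},
\]
where $C$ runs over integral curves. The value at a very general point is denoted by $\epsilon(L;1)$. A subvariety $V\ni x$ of dimension $d>0$ is \emph{Seshadri-exceptional} at $x$ if $(L^d\cdot V)=\epsilon(L,x)^d\mult_xV$.
\end{defn}

Every $d$-dimensional subvariety through a very general point has degree at least $\epsilon(L;1)^d$. Over the complex numbers there are two basic converses.

\begin{thm}\label{thm:char0}
Let $X$ be a smooth complex projective variety of dimension $n$, let $L$ be ample and let $\epsilon=\epsilon(L;1)$.
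\begin{enumerate}
\item \cite{EKL} We have $\epsilon\ge\inf\frac1d(L^d\cdot V)^{1/d}$, the infimum being over subvarieties $V$ of dimension $d>0$ through a very general point.
\item \cite{Nak,HK} If $(L^n)/\epsilon^n$ exceeds a constant depending only on $n$, then $X$ has a nontrivial rational fibration whose fibers contain Seshadri-exceptional subvarieties at their very general points.
\end{enumerate}
\end{thm}

Both statements depend on differentiating a family of divisors in the parameter direction \cite[Proposition 2.3]{EKL}, which requires generic smoothness. Musta\c{t}\u{a} and Schwede \cite{MS} raised the problem of bounding $\epsilon(L;1)$ from below in positive characteristic. Sato \cite{Sato} obtained lower bounds in dimension at most three, and R\"osler \cite{Ros} studied adjoint divisors on surfaces and threefolds. We are not aware of an analogue in the literature of (1) in higher dimensions, or of (2).

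From now on $k$ is an uncountable algebraically closed field of characteristic $p>0$, $X$ is a normal projective variety of dimension $n\ge1$ over $k$, and $L$ is a nef and big $\bQ$-Cartier $\bQ$-divisor on $X$. We put $\epsilon=\epsilon(L;1)$ and
\[
\lambda=\lambda(X,L)=\inf\{t\in\bQ_{\ge0}\mid tL-K_X\text{ is $\bQ$-effective}\}.
\]
The product $\lambda\epsilon$ does not change when $L$ is rescaled, and it is zero when $-K_X$ is pseudoeffective. It turns out that Theorem \ref{thm:char0} fails over $k$, and that $\lambda\epsilon$ controls the failure. Our main result is the following fibration theorem. By a fiber of a rational map we always mean the closure of the fiber, with its reduced structure.

\begin{thm}\label{thm:fibration}
Assume that
\[
(L^n)>n!\,\epsilon^n(4n+7+3\lambda\epsilon)^{n(n-1)/2}.
\]
Then there is a dominant rational map $X\dashrightarrow T$ with $0<\dim T<n$ whose fiber $F$ through a very general point $x$ is irreducible, contains every Seshadri-exceptional subvariety at $x$, and satisfies $\epsilon(L|_F,x)=\epsilon$.
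\end{thm}

The Ein--K\"uchle--Lazarsfeld theorem takes a similar form.

\begin{thm}\label{thm:EKL}
Through a very general point of $X$ there is a subvariety $V$ of some dimension $d>0$ such that
\[
(L^d\cdot V)\le d!\,(2\epsilon)^d(8n+11+6\lambda\epsilon)^{d(d-1)/2}.
\]
\end{thm}

\begin{cor}\label{cor:Cartier}
If $L$ is Cartier, then $\epsilon\ge c_n(1+\lambda)^{-\frac{n-1}{n+1}}$, where $c_n=\frac1{2n}(8n+17)^{-\frac{n-1}2}$.
\end{cor}

At the price of a larger exponent, the subvarieties can be chosen to form a fibration.

\begin{thm}\label{thm:bounded}
There is a constant $C$, depending only on $n$, and a dominant rational map $X\dashrightarrow T$ with $d=n-\dim T>0$, whose very general fiber $F$ is irreducible and satisfies
\[
\epsilon(L|_F;1)=\epsilon,\qquad (L^d\cdot F)\le C(1+\lambda\epsilon)^C\epsilon^d.
\]
Here $T$ may be a point.
\end{thm}

In particular, on a Fano or Calabi--Yau variety $\epsilon(L;1)$ agrees, up to a factor depending only on $n$, with the infimum of $(L^d\cdot F)^{1/d}$ over all rational fibrations. None of the constants depends on $p$, and no assumption is made on the singularities of $X$ beyond normality.

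The constants are surely not optimal, and we do not claim that the exponent in Corollary \ref{cor:Cartier} is. The exponent $n(n-1)/2$, on the other hand, is best possible.

\begin{thm}\label{thm:example}
For every $n\ge2$ and every power $q$ of $p$, there are a smooth projective rational variety $X$ of dimension $n$ and a big, base point free divisor $L$ with
\[
\epsilon=1,\qquad \lambda\le(n-1)q,\qquad (L^n)=q^{n(n-1)/2},
\]
such that every subvariety $W$ of dimension $0<d<n$ through a very general point satisfies $\epsilon(L|_W;1)\ge q$ and $(L^d\cdot W)\ge q^{d(d+1)/2}$.
\end{thm}

Letting $q\to\infty$, we see that in every characteristic the exponent $n(n-1)/2$ cannot be lowered in Theorem \ref{thm:fibration}, or in the case $d=n$ of Theorem \ref{thm:EKL}, whatever the constants.

As in \cite{EKL}, the proofs study the base locus of the divisors with large multiplicity at a very general point. The main point is to show that these divisors are also very singular along the base locus. Given one that is not, we use its multiples as columns of a Wronskian determinant. This produces a divisor that is still very singular at the original point but misses a point of the base locus. The argument needs no parameter space, and it is where $K_X$ enters. The second ingredient is an adjunction inequality for components of base loci, obtained from the trace of Frobenius, which allows induction on the dimension.

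Section \ref{sec:prelim} sets up the language of generic points and bounds volumes in terms of base loci. Section \ref{sec:mult} contains the two ingredients just described. We construct the subvarieties and fibrations in Section \ref{sec:fib}, and the examples in Section \ref{sec:ex}.

\section{Preliminary}\label{sec:prelim}

\subsection{Notation and conventions}

Varieties are integral and subvarieties are closed. A $\bQ$-divisor is $\bQ$-effective if it is $\bQ$-linearly equivalent to an effective one. We write $V^\nu$ for the normalization of $V$, and we keep the letter $L$ for pullbacks of $L$. Theorems \ref{thm:fibration}, \ref{thm:EKL} and \ref{thm:bounded} are invariant under rescaling $L$, so we assume throughout that $L$ is Cartier. For $u\ge0$ set
\begin{equation}\label{eq:kappa}
\kappa(u)=\kappa_X(u)=3+\frac u\epsilon(4n+4+3\lambda\epsilon).
\end{equation}

\subsection{Generic points}

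Fix a countable algebraically closed field $k_0\subseteq k$ over which $X$, $L$ and $K_X$ are defined. A \emph{small field} is a countable algebraically closed field between $k_0$ and $k$. For a subvariety $W$, let $k_0\langle W\rangle$ be the smallest field containing $k_0$ over which the ideal of $W$ is defined, and let $k_W$ be its algebraic closure. An element of $\Aut(k/k_0)$ preserves $W$ if and only if it fixes $k_0\langle W\rangle$ pointwise.

Let $k_1\supseteq k_W$ be small. A point of $W(k)$ is \emph{generic in $W$ over $k_1$} if it lies in no proper closed subset of $W$ defined over $k_1$. When no field is mentioned, we mean $k_1=k_W$. These points form the complement of a countable union of proper closed subsets. We use the following elementary facts freely.
\begin{enumerate}
\item The group $\Aut(k/k_1)$ acts transitively on the points of $W$ that are generic over $k_1$. In particular $\epsilon(L,x)=\epsilon$ for every generic $x\in X$.
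\item If $V\subseteq W$ contains a generic point of $W$, and $k_1$ contains $k_V$ and $k_W$, then points generic in $V$ over $k_1$ are generic in $W$.
\item A generic point $x\in X$ is smooth and lies on no divisor defined over $k_0$. In particular $L\sim_\bQ A+E$ with $A$ ample, $E\ge0$ and $x\notin\Supp E$. Hence $\epsilon>0$, and $L$ is big on every subvariety through $x$.
\end{enumerate}

\begin{lem}\label{lem:fiber}
Let $F$ be a subvariety and let $x$ be a point that is generic both in $X$ and in $F$. If $F$ is stable under $\Aut(k/k_0(x))$, then $F$ is the fiber through $x$ of a dominant rational map $X\dashrightarrow T$ defined over $k_0$.
\end{lem}

\begin{proof}
The field $k_0\langle F\rangle$ is finitely generated over $k_0$ and fixed by $\Aut(k/k_0(x))$. So $K=k_0\langle F\rangle^{q}$ lies in $k_0(x)\cong k_0(X)$ for some power $q$ of $p$. Let $X\dashrightarrow T$ correspond to this inclusion. Its fiber through $x$ is the smallest closed set that contains $x$ and is cut out by equations over $K$. The set $F$ is cut out by equations over $K$, and $x$ is generic in $F$ over $\overline K=k_F$. Hence this fiber is $F$.
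\end{proof}

\subsection{Base loci and volumes}

For a smooth point $x$ and a real number $t\ge0$, let
\[
B_t(x)=\bigcap\{\Supp D\mid 0\le D\sim_\bQ L,\ \mult_xD>t\},
\]
the empty intersection being $X$. This closed set contains $x$, increases with $t$, and is defined over any small field over which $x$ is. We have $\sigma B_t(x)=B_t(\sigma x)$ for $\sigma\in\Aut(k/k_0)$.

\begin{lem}\label{lem:basic}
Let $x\in X$ be generic.
\begin{enumerate}
\item If $0<\epsilon'<\epsilon$ is rational, then $aL$ separates $a\epsilon'$-jets at $x$ for all sufficiently large and divisible $a$.
\item If $r>\epsilon$, then $B_r(x)$ contains every curve $C$ with $(L\cdot C)<r\mult_xC$, and every Seshadri-exceptional subvariety at $x$. In particular $\dim_xB_r(x)\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\pi$ be the blow-up of $x$, with exceptional divisor $E_x$, and write $L\sim_\bQ A+E$ as above.

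(1) Take a rational $\epsilon''\in(\epsilon',\epsilon)$ and put $A'=(1-\delta)L+\delta A$. For small rational $\delta>0$ the divisor $\pi^*A'-\epsilon''E_x$ is ample. By Serre vanishing, $aA'$ separates $(a\epsilon''-1)$-jets at $x$ for large divisible $a$. Now use $L\sim_\bQ A'+\delta E$.

(2) Let $0\le D\sim_\bQ L$ have multiplicity $\mu>r$ at $x$. A curve $C\not\subseteq\Supp D$ has $(L\cdot C)\ge\mu\mult_xC$. More generally, suppose $x\in V\not\subseteq\Supp D$ with $d=\dim V>0$. The nef class
\[
\pi^*L-\epsilon E_x\equiv\tfrac\epsilon\mu(\pi^*D-\mu E_x)+\left(1-\tfrac\epsilon\mu\right)\pi^*L
\]
is then big on the strict transform of $V$, so $(L^d\cdot V)>\epsilon^d\mult_xV$.
\end{proof}

In characteristic zero the next inequality is due to Ambro and Ito \cite{AI}, who build on Nakamaye's jet count \cite{Nak}. We use their way of counting. We differentiate only initial forms, which is possible in any characteristic.

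\begin{prop}\label{prop:volume}
Let $x\in X$ be generic, and suppose that $\dim_xB_{t_i}(x)\ge i$ for $i=1,\dots,n$. Then $(L^n)\le n!\,t_1\cdots t_n$.
\end{prop}

\begin{proof}
Near $x$, choose \'etale coordinates $z_1,\dots,z_n$ and a trivialization of $L$, all defined over $k_0$. Put $w=z-z(x)$ and fix $m>0$. Let $A_j\subseteq k[w]_j$ consist of the degree $j$ terms of those sections of $mL$ that have order at least $j$ at $x$. Then $h^0(mL)=\sum_j\dim A_j$. We claim that the Hasse derivatives satisfy
\begin{equation}\label{eq:derivative}
\partial_w^{[\alpha]}A_j\subseteq A_{j-|\alpha|}.
\end{equation}

Identify $K=k_0(x)$ with $k_0(X)$, and let $s_1,\dots,s_h\in K$ be a basis of $H^0(mL)$ defined over $k_0$. Let $I$ be the kernel of multiplication $K\otimes_{k_0}K\to K$. The $I$-adic completion is $K[[w]]$ with $w=1\otimes z-z\otimes1$. For $c_i\in K$, the Taylor series of the section $\sum c_is_i$ at $x$ is the image of $\sum c_i\otimes s_i$. Since $A_j$ is defined over $K$, it suffices to treat such sections.

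Let $\delta^{[\alpha]}$ be the Hasse derivatives of $K$ with respect to $z$. By the Leibniz rule, $\delta^{[\alpha]}\otimes1$ maps $I^{j+1}$ into $I^{j+1-|\alpha|}$. For $|\beta|=j$ it maps $(c\otimes1)w^\beta$ to $(-1)^{|\alpha|}(c\otimes1)\partial_w^{[\alpha]}w^\beta$ modulo the same ideal. So if $\sum c_is_i$ has order at least $j$ and degree $j$ term $P$, then $\sum\delta^{[\alpha]}(c_i)s_i$ has order at least $j-|\alpha|$, and its term of that degree is $\pm\partial_w^{[\alpha]}P$. This proves \eqref{eq:derivative}.

Choose an irreducible cone $Z_i$ of dimension $i$ in the tangent cone of $B_{t_i}(x)$ at $x$. If $j>mt_i$, then $A_j$ vanishes on $Z_i$. By \eqref{eq:derivative}, every $P\in A_j$ has multiplicity at least $j-mt_i$ at all points of $Z_i$.

After a general linear change of the $w$'s, each $Z_i$ is finite over the last $i$ coordinates. Give the variables integer weights $0<\omega_1<\dots<\omega_n$ that distinguish the monomials of degree $j$. Let $w^a$ be the monomial of lowest weight in a nonzero $P\in A_j$. Substitute $\tau^{\omega_l}w_l$ for $w_l$ and let $\tau\to0$. Then $P$ degenerates to a multiple of $w^a$, and $Z_i$ to an $i$-dimensional cone $Z_i'$. For $l\le n-i$, the variable $w_l$ satisfies on $Z_i$ a monic homogeneous equation over the last $i$ variables, and its term of lowest weight is a power of $w_l$. Hence $Z_i'=\{w_1=\dots=w_{n-i}=0\}$. Semicontinuity of multiplicity gives $a_1+\dots+a_{n-i}\ge j-mt_i$, so $a_{n-i+1}\le mt_i$.

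The number of lowest monomials of elements of $A_j$ is $\dim A_j$. Therefore $h^0(mL)\le\prod_i(mt_i+1)$, and we let $m\to\infty$.
\end{proof}

\section{Multiplicities and adjunction along base loci}\label{sec:mult}

We first give a substitute for the differentiation lemma. Determinants of jets are a classical way to relate a linear system to the canonical class, as in the Pl\"ucker formulas. Here we arrange that a definite fraction of the columns comes from multiples of one given section.

\begin{prop}\label{prop:Wronskian}
Let $x,y$ be generic points of $X$ with $y\in B_s(x)$, where $s\ge\epsilon$. Then every effective $D\sim_\bQ L$ satisfies
\[
\mult_xD\le s\,\kappa(\mult_yD).
\]
In particular, $\mult_xD>s\kappa(r)$ implies $\mult_yD>r$, and $B_r(y)\subseteq B_{s\kappa(r)}(x)$ for every $r\ge0$.
\end{prop}

\begin{proof}
Put $t=\mult_xD$, and fix rational numbers $u>\mult_yD$, $0<\epsilon'<\epsilon$ and $\lambda'>\lambda$. Let $m$ be sufficiently large and divisible, and let $f\in H^0(mL)$ define $mD$. Set
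\[
j=mu,\qquad l=(n+1)j,\qquad a=l/\epsilon',\qquad N=\binom{n+l}n,\qquad R=\binom{n+l-j}n.
\]
Then
\[
\frac RN=\prod_{i=1}^n\frac{nj+i}{(n+1)j+i}\ge\left(\frac n{n+1}\right)^n>\frac13.
\]
By Lemma \ref{lem:basic}, both $aL$ and $(a+m)L$ separate $l$-jets at $y$. Since $f$ has order at most $j$ at $y$, it generates an ideal of dimension at least $R$ in $\cO_{X,y}/\fm_y^{l+1}$. So there are sections $h_1,\dots,h_N$ of $(a+m)L$ whose $l$-jets at $y$ form a basis, with $h_1,\dots,h_R\in f\cdot H^0(aL)$.

On the smooth locus of $X$, the bundle of $l$-jets of $(a+m)L$ has rank $N$. Its graded pieces are $\mathrm{Sym}^i\Omega_X\otimes\cO_X((a+m)L)$ for $0\le i\le l$. The wedge product of the jets of the $h_i$ is a section of its determinant. As $X$ is normal, this section defines an effective Weil divisor
\[
\Theta\sim N(a+m)L+\frac{Nl}{n+1}K_X=N\big((a+m)L+jK_X\big),\qquad y\notin\Supp\Theta.
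\]
Near $x$, the equation of $\Theta$ is the determinant of the Hasse derivatives $\partial^{[\alpha]}h_i$ with $|\alpha|\le l$. Every entry in the first $R$ columns has order at least $mt-l$ at $x$. Hence
\[
\mult_x\Theta\ge R\max\{mt-l,0\}\ge\tfrac N3(mt-l).
\]

Choose an effective $G\sim_\bQ\lambda'L-K_X$ defined over $k_0$. It misses $y$, and so does the effective divisor
\[
D'=\frac{\Theta+NjG}{N(a+m+j\lambda')}\sim_\bQ L.
\]
Since $y\in B_s(x)$, we must have $\mult_xD'\le s$. Thus $mt-l\le3s(a+m+j\lambda')$, that is,
\[
t\le3s+\left(n+1+\frac{3s(n+1)}{\epsilon'}+3s\lambda'\right)u.
\]
Let $u$, $\epsilon'$, $\lambda'$ tend to $\mult_yD$, $\epsilon$, $\lambda$, and use $n+1\le(n+1)s/\epsilon$. This gives the stated inequality. The other assertions follow because $\kappa$ is strictly increasing.
\end{proof}

Next we bound the canonical class of a component of a base locus. The device of twisting the Frobenius trace by a maximal product of local equations comes from \cite[\S3]{CTX}. It is also used in \cite[\S4]{Zhuang}, together with the observation that a fixed nonreduced structure is negligible for high powers of Frobenius. We apply it at the generic point of a subvariety.

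\begin{prop}\label{prop:adjunction}
Let $V\subsetneq X$ be a subvariety of dimension $d>0$ containing a generic point of $X$. Suppose that $V$ is an irreducible component of the common support of a family of effective divisors $D\sim_\bQ L$, each with $\mult_VD\ge r>0$. Then
\[
\lambda(V^\nu,L)\le\lambda+\frac{n-d}r.
\]
\end{prop}

\begin{proof}
We may assume the family is finite, say $mD_i=\operatorname{div}f_i$ with $f_i\in H^0(mL)$. Let $(S,\fp)$ be the local ring of $X$ along $V$. It is regular of dimension $n-d$. The ideal $\fa\subseteq S$ generated by the $f_i$ satisfies $\fp^b\subseteq\fa\subseteq\fp^{\lceil mr\rceil}$ for some $b$. Write $L\sim_\bQ A+E$ with $A$ ample and $V\not\subseteq\Supp E$. Then there is an integer $c>0$ such that $\fp$ is generated by sections of $cL$, and such that $cL|_V$ has a nonzero section $h$ lying in the conductor of $V^\nu\to V$.

Fix a rational $\lambda'>\lambda$. Below $q=p^e$, and $O(1)$ denotes a quantity bounded independently of $e$. Choose positive integers $\ell$, $a_0$ such that $\ell\lambda'$ is an integer and both $|\ell\lambda'L-\ell K_X|$ and $|a_0L-K_X|$ are nonempty. These systems have members defined over $k_0$, which do not contain $V$. Dividing $q-1$ by $\ell$ with remainder, we obtain a section of $a_qL+(1-q)K_X$ that does not vanish along $V$, where $a_q=\lambda'(q-1)+O(1)$. By duality for Frobenius it corresponds to a map
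\[
\phi:\Fr^e_*\cO_X(-a_qL)\to\cO_X
\]
that generates $\operatorname{Hom}_S(\Fr^e_*S,S)$ as an $\Fr^e_*S$-module. Since $\Fr^e_*S$ is free over $S$, for any ideal $J\subseteq S$ we have
\begin{equation}\label{eq:Fedder}
\phi(\Fr^e_*J)\subseteq\fp\iff J\subseteq\fp^{[q]}.
\end{equation}

Let $v$ be the largest integer with $\fa^v\not\subseteq\fp^{[q]}$. As $\fp^{(n-d)(q-1)+1}\subseteq\fp^{[q]}$, we have $vmr\le(n-d)(q-1)$. Choose a product $f\notin\fp^{[q]}$ of $v$ of the $f_i$, repetitions allowed. Then $f\fp^b\subseteq f\fa\subseteq\fp^{[q]}$. Multiplying $f$ by fewer than $b$ of the chosen generators of $\fp$, we reach a section $g\in H^0(b_qL)$ with
\[
g\notin\fp^{[q]},\qquad g\fp\subseteq\fp^{[q]},\qquad b_q\le\frac{n-d}r(q-1)+bc.
\]

Consider the composition of $\phi(g\,\cdot)$ with $\cO_X\to\cO_V$. By \eqref{eq:Fedder} it is nonzero and kills the ideal of $V$ after localizing at $\fp$. Since $V$ is integral, it kills that ideal everywhere. So it induces a nonzero map $\Fr^e_*\cO_V(-(a_q+b_q)L)\to\cO_V$. Precomposing with multiplication by $h$ gives a nonzero map
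\[
\Fr^e_*\cO_{V^\nu}(-(a_q+b_q+c)L)\to\cO_{V^\nu}.
\]
It is $\cO_{V^\nu}$-linear, because it is generically so and the target is torsion free. By duality on $V^\nu$, the divisor $(a_q+b_q+c)L-(q-1)K_{V^\nu}$ has a nonzero section. Divide by $q-1$, and let $e\to\infty$ and then $\lambda'\to\lambda$.
\end{proof}

Together, the two propositions give the inductive step.

\begin{cor}\label{cor:induction}
Let $x\in X$ be generic, $r>\epsilon$ and $s\ge\epsilon$. Let $V\ni x$ be a subvariety of dimension $0<d<n$ that is contained in $B_s(x)$ and is an irreducible component of $B_{s\kappa(r)}(x)$. Then $\epsilon(L|_{V^\nu};1)=\epsilon$, and $\kappa_{V^\nu}(u)\le\kappa_X(u)$ for all $u\ge0$.
\end{cor}

\begin{proof}
Let $y\in V$ be very general. It is generic in $X$, smooth on $V$, and lies on no other component of $B_{s\kappa(r)}(x)$. By Lemma \ref{lem:basic} and Proposition \ref{prop:Wronskian}, every curve with $(L\cdot C)<r\mult_yC$ lies in $B_r(y)\subseteq B_{s\kappa(r)}(x)$, hence in $V$. Since $r>\epsilon$, this gives $\epsilon(L|_V,y)=\epsilon$.

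By Proposition \ref{prop:Wronskian} again, each divisor in the definition of $B_{s\kappa(r)}(x)$ has multiplicity greater than $r$ at all generic points of $V$, hence along $V$. Proposition \ref{prop:adjunction} gives $\lambda(V^\nu,L)\,\epsilon\le\lambda\epsilon+n-d$. The inequality for $\kappa$ now follows from \eqref{eq:kappa}.
\end{proof}

\section{Construction of fibrations}\label{sec:fib}

We obtain fibrations by attaching base loci to one another until nothing new appears. This follows the familiar construction of quotients by chains of subvarieties \cite[IV.4]{Kol}, which is also the pattern of \cite{HK}. Proposition \ref{prop:Wronskian} measures the cost of each step.

\begin{defn}
Let $r>\epsilon$. A subvariety $W$ containing a generic point of $X$ is \emph{$r$-closed} if for one (equivalently, every) generic point $y$ of $W$, all components of $B_r(y)$ through $y$ lie in $W$.
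\end{defn}

\begin{lem}\label{lem:closure}
Let $x\in X$ be generic and $r>\epsilon$. Among the $r$-closed subvarieties in which $x$ is generic there is a smallest one, $F_r(x)$. Put $d=\dim F_r(x)$ and $s_i=r\kappa(r)^{i-1}$. Then $d\ge1$,
\[
F_r(x)\subseteq B_{s_d}(x),\qquad\text{and}\qquad\dim_xB_{s_i}(x)\ge i\quad(1\le i\le d).
\]
\end{lem}

\begin{proof}
We construct subvarieties $x\in V_1\subsetneq V_2\subsetneq\cdots$ with $V_j\subseteq B_{s_j}(x)$. Let $V_1$ be a positive dimensional component of $B_r(x)$ through $x$, which exists by Lemma \ref{lem:basic}.

Suppose $V_j$ is not $r$-closed. Let $k_1$ be a small field of definition of $x$ and $V_j$. Choose $y\in V_j$ generic over $k_1$, and a component $Z\ni y$ of $B_r(y)$ not contained in $V_j$. Let $V_{j+1}$ be the smallest closed set defined over $k_1$ that contains $Z$. It is irreducible. It contains $y$, hence $V_j$, and it is strictly larger than $V_j$. By Proposition \ref{prop:Wronskian} we have $Z\subseteq B_{s_{j+1}}(x)$. This set is defined over $k_1$, so it contains $V_{j+1}$.

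The process ends with an $r$-closed subvariety $F=V_m$. Since $\dim V_j\ge j$, the displayed assertions hold for $F$.

Now let $W$ be $r$-closed with $x$ generic in $W$. We show by induction that $V_j\subseteq W$, the case $j=1$ being the definition. Assume $V_j\subseteq W$, and let $k_2$ be a small field containing $k_1$ and $k_W$. Replacing $(y,Z)$ by a conjugate under $\Aut(k/k_1)$ does not change $V_{j+1}$. So we may assume that $(y,Z)$ is defined over a small field that is linearly disjoint from $k_2$ over $k_1$. Then $y$ is generic in $V_j$ over $k_2$, and $V_{j+1}$ is also the smallest closed set defined over $k_2$ that contains $Z$. As $x\in V_j\subseteq W$, the point $y$ is generic in $W$. Hence $Z\subseteq W$, and so $V_{j+1}\subseteq W$. Thus $F\subseteq W$.

It remains to see that $x$ is generic in $F$. Let $y$ be generic in $F$, and choose $\sigma\in\Aut(k/k_0)$ with $\sigma x=y$. Then $\sigma^{-1}F$ is $r$-closed and $x$ is generic in it. By the previous paragraph $F\subseteq\sigma^{-1}F$, and the two are equal because they have the same dimension.
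\end{proof}

Minimality implies that $\sigma F_r(x)=F_r(\sigma x)$ for $\sigma\in\Aut(k/k_0)$, and that $F_r(x)\subseteq F_{r'}(x)$ for $r\le r'$. We can now prove the positive results of the introduction. Throughout, $x$ is a generic point of $X$. Since all such points are conjugate over $k_0$, it suffices to treat one of them.

\begin{proof}[Proof of Theorem \ref{thm:fibration}]
Since $\kappa(\epsilon)=4n+7+3\lambda\epsilon$, there is $r>\epsilon$ with
\[
(L^n)>n!\,r^n\kappa(r)^{n(n-1)/2}.
\]
Let $F=F_r(x)$. If $F=X$, then Lemma \ref{lem:closure} and Proposition \ref{prop:volume} contradict this inequality. So $0<\dim F<n$. By Lemma \ref{lem:fiber}, $F$ is the fiber through $x$ of a rational map defined over $k_0$. It is smooth at $x$ and contains all components of $B_r(x)$ through $x$. The remaining assertions follow from Lemma \ref{lem:basic}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:EKL}]
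We use induction on $n$. Let $r=2\epsilon$, so that $\kappa(r)=8n+11+6\lambda\epsilon$, and put $s_i=r\kappa(r)^{i-1}$. If $\dim_xB_{s_i}(x)\ge i$ for all $i\le n$, then $V=X$ works by Proposition \ref{prop:volume}.

Otherwise, since the inequality holds for $i=1$, there is $1\le i<n$ with
\[
\dim_xB_{s_i}(x)\ge i\ge\dim_xB_{s_{i+1}}(x).
\]
An $i$-dimensional component $W\ni x$ of $B_{s_i}(x)$ is then a component of $B_{s_{i+1}}(x)$. By Corollary \ref{cor:induction}, $(W^\nu,L)$ has the same $\epsilon$, and $\kappa_{W^\nu}(r)\le\kappa(r)$. By induction, a subvariety satisfying the required bound passes through a very general point of $W^\nu$. It maps birationally onto a subvariety of $X$ containing a generic point, and a conjugate of this image passes through $x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Cartier}]
In Theorem \ref{thm:EKL} we have $(L^d\cdot V)\ge1$, so
\[
1\le2n\epsilon(8n+11+6\lambda\epsilon)^{(n-1)/2}.
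\]
If $\lambda\epsilon\le1$, this gives $\epsilon\ge c_n$. Otherwise it gives $\epsilon^{(n+1)/2}\ge c_n\lambda^{-(n-1)/2}$. As $c_n\le1$, the claim follows in both cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Put $r_0=2\epsilon$ and $r_{j+1}=r_j\kappa(r_j)^n$. Then $r_n/\epsilon$ is a polynomial in $\lambda\epsilon$ whose coefficients depend only on $n$. By induction on $n$ we define a subvariety $G$ of some dimension $d>0$, in which $x$ is generic, such that
\[
\epsilon(L|_G,x)=\epsilon,\qquad(L^d\cdot G)\le d!\,r_n^d.
\]
The subvarieties $F_{r_0}(x)\subseteq\dots\subseteq F_{r_n}(x)$ have dimensions between $1$ and $n$. So there is a least $j<n$ with $F_{r_j}(x)=F_{r_{j+1}}(x)$. Call this subvariety $F$.

If $F=X$, take $G=X$. Lemma \ref{lem:closure} and Proposition \ref{prop:volume} give $(L^n)\le n!\,r_{j+1}^n\le n!\,r_n^n$.

If $F\ne X$, put $s=r_j\kappa(r_j)^{n-1}$. Then $F\subseteq B_s(x)$ by Lemma \ref{lem:closure}. As $F$ is $r_{j+1}$-closed and $r_{j+1}=s\kappa(r_j)$, it is a component of $B_{s\kappa(r_j)}(x)$. By Corollary \ref{cor:induction}, $(F^\nu,L)$ has the same $\epsilon$, and its numbers $r_i$ are at most those of $X$. Apply the construction to $(F^\nu,L,x)$ with $k_F$ in place of $k_0$, and let $G$ be the image in $X$ of the result. It has the required properties.

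This construction involves no choices. Every element of $\Aut(k/k_0(x))$ therefore preserves $F$ and $k_F$, and inductively $G$. By Lemma \ref{lem:fiber}, $G$ is the fiber through $x$ of a rational map defined over $k_0$.
\end{proof}

\section{Examples}\label{sec:ex}

Our examples are the Deligne--Lusztig compactifications of Drinfeld's half-spaces \cite{DL}, polarized by an inseparable map to the dual projective space. For these varieties and their inseparable maps, see also \cite{PS,Langer}. We carry out the computations that we need.

Fix $n\ge2$ and a power $q$ of $p$. Let $\Phi$ be the map on $k^{n+1}$ that raises every coordinate to the $q$-th power. Let $\mathrm{Fl}$ be the variety of flags $0=V_0\subset V_1\subset\dots\subset V_{n+1}=k^{n+1}$, and put
\[
Z=\{(V_\bullet,W_\bullet)\in\mathrm{Fl}\times\mathrm{Fl}\mid W_i\subseteq V_{i+1}\text{ for }1\le i\le n-1\}.
\]
Choosing $V_n,\dots,V_1$ in turn exhibits $Z$ as a tower of $n$ $\bP^1$-bundles over the second factor. Since $d\Phi=0$, the graph of $\Phi$ meets $Z$ transversally. Hence the flags with $\Phi V_i\subseteq V_{i+1}$ for all $i$ form a smooth projective scheme of dimension $n$.

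The open subset $\Omega$ where $\Phi V_i\neq V_i$ for $1\le i\le n$ consists of the flags $V_i=\langle v,\Phi v,\dots,\Phi^{i-1}v\rangle$ with $v,\dots,\Phi^nv$ linearly independent. It is isomorphic to a nonempty open subset of $\bP^n$. Let $X$ be the component containing $\Omega$. Let $\psi:X\to(\bP^n)^\vee$ send a flag to $V_n$, and put $L=\psi^*\cO(1)$.

\begin{lem}\label{lem:exK}
The divisor $(n-1)qL-K_X$ is $\bQ$-effective.
\end{lem}

\begin{proof}
Put $\ell_i=c_1(V_i/V_{i-1})$ and $H_i=c_1(k^{n+1}/V_i)=\ell_{i+1}+\dots+\ell_{n+1}$. The $H_i$ are base point free, $H_n=\ell_{n+1}=L$, and $\sum_i\ell_i=0$. The normal bundle of $X$ in $\mathrm{Fl}$ is filtered by the bundles $\mathcal{H}om(\Phi^*(V_i/V_{i-1}),k^{n+1}/V_{i+1})$ for $1\le i\le n-1$. By adjunction,
\[
K_X=-\sum_{i<j}(\ell_j-\ell_i)+\sum_{j\ge i+2}(\ell_j-q\ell_i)=(q-1)(H_1+\dots+H_{n-1})-H_1-H_n.
\]
For $1\le i\le n$, the natural map $\Phi^*(V_i/V_{i-1})\to V_{i+1}/V_i$ is nonzero on $\Omega$, so $\ell_{i+1}-q\ell_i$ is effective. Hence $q^{j-n-1}L-\ell_j$ is $\bQ$-effective for every $j$. Summing over $j>i$ shows that $\frac q{q-1}L-H_i$ is $\bQ$-effective, and the lemma follows.
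\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $x=[v]\in\Omega$. The hyperplane $\psi(x)$ has equation $h=\det(\,\cdot\,,v,\dots,\Phi^{n-1}v)$. The form $\Phi^jh$ vanishes on $\Phi^jv,\dots,\Phi^{j+n-1}v$ but not on $\Phi^{j-1}v$. It follows that $h,\Phi h,\dots,\Phi^nh$ are linearly independent, and that the common kernel of the first $n$ of them is spanned by $\Phi^{n-1}v$. So $\psi$ is injective on $\Omega$ and $L$ is big. Lemma \ref{lem:exK} gives $\lambda\le(n-1)q$.

Now let $x$ be generic, so that $\psi^{-1}(\psi(x))=\{x\}$. For $0\le i\le n-1$, the vector $\Phi^iv$ defines a section $s_i$ of $L$. These $n$ sections cut out the fiber of $\psi$ through $x$. Use the local coordinates given by $v'=v+\sum_{j=1}^nz_j\Phi^jv$, and let $h'$ be the form attached to $v'$. Since $h'(\Phi^iv')=0$, we have
\[
s_i=h'(\Phi^iv)=-\sum_{j=1}^nz_j^{q^i}\,h'(\Phi^{i+j}v).
\]
Thus $s_i$ has order $q^i$ at $x$. Its initial form involves only $z_{n-i},\dots,z_n$ and contains $z_{n-i}^{q^i}$. These initial forms vanish simultaneously only at the origin, so
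\[
(L^n)=\deg\psi=\prod_{i=0}^{n-1}q^i=q^{n(n-1)/2}.
\]

Near $x$, the set $\Gamma_x=\{s_1=\dots=s_{n-1}=0\}$ is a curve. Let $C$ be a component of it through $x$. The section $s_0$ vanishes on $C$ only at $x$, and its divisor is transversal to the tangent cone of $C$. So $(L\cdot C)=\mult_xC$. On the other hand, if a curve $C'\ni x$ is not contained in $\Gamma_x$, then some $s_i$ with $i\ge1$ does not vanish on it, and $(L\cdot C')\ge q\mult_xC'$. Hence $\epsilon=1$. Note also that $\psi(C)$ is the line $\langle h,\Phi h\rangle$.

Let $W$ be a subvariety of dimension $0<d<n$ containing a generic point of $X$, and let $x$ now be generic in $W$. We claim that $x$ is isolated in $W\cap\Gamma_x$. If not, the affine cone $\widehat W$ over $\psi(W)$ contains $\langle h,\Phi h\rangle$ for a dense set of $h\in\widehat W$. Then $\widehat W$ is stable under all the maps $1+t\Phi$ with $t\in k$. Every operator $1+a_1\Phi+\dots+a_n\Phi^n$ is a composite of such maps, since additive polynomials over $k$ factor completely. As $h,\dots,\Phi^nh$ form a basis, $\widehat W$ is the whole space. This contradicts $d<n$ and proves the claim.

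Consequently every curve $C'\subseteq W$ through $x$ has $(L\cdot C')\ge q\mult_xC'$, so $\epsilon(L|_W;1)\ge q$.

The claim also shows that the common zero set of $s_i,\dots,s_{n-1}$ on $W$ has dimension at most $i-1$ at $x$. For $i=d,d-1,\dots,1$ in turn, choose a general linear combination $\sigma_i$ of $s_i,\dots,s_{n-1}$. Each choice lowers the dimension of the common zero set at $x$ by one. So $x$ is an isolated common zero of $\sigma_1,\dots,\sigma_d$ on $W$, with intersection multiplicity at least $q\cdot q^2\cdots q^d$. Since $L$ is base point free, the rest of the intersection contributes nonnegatively \cite[Theorem 12.2]{Ful}. Therefore $(L^d\cdot W)\ge q^{d(d+1)/2}$.
\end{proof}

\begin{rem}
Adding a small ample $\bQ$-divisor to $L$ does not increase $\lambda$, and does not decrease degrees or Seshadri constants. The curves $C\subseteq\Gamma_x$ keep $\epsilon$ close to $1$. So the exponent remains optimal for ample divisors on smooth varieties, and both parts of Theorem \ref{thm:char0} fail in every positive characteristic and every dimension $n\ge2$.
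\end{rem}

\end{document}
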